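\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\cH{{\mathcal H}}
\def\V{{\mathcal V}}
\def\gA{{\mathfrak A}}
\def\e{\varepsilon}
\def\Ad{\operatorname{Ad}}
\def\im{\operatorname{Im}}

\title{Haag--Kastler Nets and Relevant Perturbations\\ of Conformal Field Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the quantum field theory obtained by adding a scalar field of scaling dimension $0<d<1$ to the Hamiltonian of a two-dimensional conformal field theory. The starting point is any conformal net whose conformal Hamiltonian has compact resolvent, and the coupling is arbitrary. The result is a Poincar\'e covariant local net with a locally normal vacuum state of positive energy, whose short distance limit is the given conformal theory. In particular the $\Phi_{1,2}$ perturbations of all unitary minimal models, and the $\Phi_{2,1}$ perturbations of those with $c>1/2$, exist as Haag--Kastler nets.
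\end{abstract}

{\small\tableofcontents}

\section{Introduction}

This paper takes up the programme of obtaining two-dimensional quantum field theories by perturbing conformal ones, and solves the existence problem in the range where no counterterm is needed.

The programme goes back to Zamolodchikov \cite{Za}. One chooses a conformal field theory with Hamiltonian $P$ and a scalar field $\Phi$ of dimension $d<2$, and considers
\begin{equation}\label{formal}
H=P+\lambda\int\Phi(0,x)\,dx .
\end{equation}
This should be the Hamiltonian of a relativistic local theory which reduces to the conformal one at short distances. Many exact scattering matrices have been proposed on this basis, and truncations of \eqref{formal} are a standard numerical tool \cite{YZ}. For $d<1$ perturbation theory has no ultraviolet divergence, whereas for $d\geq1$ the vacuum energy diverges at second order.

The existing constructions depend on additional structure in the model. For $P(\varphi)_2$ \cite{GJ} and for sine-Gordon models \cite{FS,BFR} this is a free field. The Ising model in a magnetic field has been obtained from the lattice, together with its mass gap \cite{CGN,CJN}. Lechner \cite{Le} starts from a scattering matrix without bound state poles. J\"akel and Tanimoto \cite{JT} proposed to work directly with a conformal net. For charged fields of the $U(1)$ current on de Sitter space they verified the Lorentz commutation relations in a weak sense, leaving selfadjointness and the construction of the net open. We know of no earlier construction which applies to a general conformal field theory, or to the series of minimal models.

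What is missing in general is a way to control the interaction by the energy \emph{near} the point where it acts. Our approach comes from the work of Carpi, Hillier, Kawahigashi and Longo on spectral triples \cite{CHKL}. They split a global generator by a partition of unity and, extending an idea of \cite{BG}, dominate a local field by the resolvent of a smeared stress-energy tensor. The remainder is discarded by the quantum energy inequality of Fewster and Hollands \cite{FH}. Their estimate uses the fact that the square of the supercurrent is the stress-energy tensor. In \cite{CTW} it was extended to chiral primary fields which obey an optimal global energy bound.

The plan of the paper is as follows. In Section \ref{S:local} we prove local energy bounds for arbitrary local operators. We keep the partition of unity, the resolvent and the energy inequality, and replace supersymmetry by positivity under the modular reflection. The resulting Schwarz inequality is a type III version of the reflection positivity estimates for spin systems \cite{DLS}.

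In Section \ref{S:field} we use these bounds to obtain $\Phi$, at sharp time, as a limit of bounded operators $\Phi_\e$ of norm $O(\e^{-d})$, localised in regions of size $\e$. Fields were obtained by rescaling bounded operators by Fredenhagen and J\"orss \cite{FJ}; see \cite{HT} for the complete chiral theory. What we need in addition is convergence relative to the energy, with an error proportional to the volume.

Section \ref{S:net} contains the construction of the net, by a variant of the method of local scattering operators \cite{BF}. The regularised interaction violates causality and Lorentz covariance by $O(\e^{2-2d})$ in operator norm, so both are restored in the limit. In Section \ref{S:vac} we construct the vacuum. The local energy bounds give local normality, and the spectrum condition follows because the minimal energy density is the same in all frames. The main result is Theorem \ref{main}.

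We do not treat the range $1\le d<2$, and we make no claim on the mass spectrum or on uniqueness of the vacuum.

\section{Preliminaries on two-dimensional conformal nets}\label{S:prel}

We use coordinates $(t,x)$ on Minkowski space and put $x^\pm=x\pm t$. A double cone is a product of two bounded open intervals in the coordinates $x^\pm$. Thus $O_I=I\times I$ has base $I$ on the line $\Sigma_0=\{t=0\}$.

Let $\B$ be a local, diffeomorphism covariant net on two-dimensional Minkowski space in the sense of \cite{KL}, acting on $\cH$, with unique vacuum vector $\Omega$ and vacuum state $\omega_0$. We write
\[
\B(I)=\B(O_I),\qquad M=\B((-1,1)).
\]
We shall use the following known facts.

\medskip\noindent
$(a)$ \emph{Covariance} \cite{BGL,KL}. A proper orthochronous Poincar\'e transformation $L$ acts by $\alpha_L=\Ad U(L)$, and the dilation by $s>0$ acts by $\delta_s=\Ad D_s$. We abbreviate $\alpha_x=\alpha_{(0,x)}$. The vector $\Omega$ is cyclic and separating for each $\B(O)$. The algebra $\B(O)$ is generated by the $\B(O_0)$ with $\overline{O_0}\subset O$, and is the intersection of the $\B(O_1)$ with $\overline O\subset O_1$. Moreover $\bigcap_{r>0}\B((-r,r))=\CC1$.

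\medskip\noindent
$(b)$ \emph{Stress-energy tensor} \cite{BS,KL}. Call a real function $f$ on $\RR$ a vector field if $f$ and $\tilde f(x)=x^2f(1/x)$ are smooth on $\RR$. There are two commuting chiral stress-energy tensors $T^\pm$, with central charges $c_\pm$, and we put $T=T^++T^-$. With $h(x)=(1+x^2)/2$, the Hamiltonian and the conformal Hamiltonian are
\[
P=T(1),\qquad K=T(h)=L_0^++L_0^- .
\]
For a vector field $f$, the operator $T(f)$ is selfadjoint, its domain contains $D(K)$, and $C^\infty(K)$ is an invariant core. It is affiliated with $\B(I)$ if $f$ has support in $I$. We have $0\le P\le2K$, and $(1+P)^2(1+K)^{-2}$ is bounded. For $|v|<1$,
\[
U(t,vt)=e^{itP_v},\qquad P_v=(1+v)T^+(1)+(1-v)T^-(1),
\]
so that $(1-|v|)P\le P_v\le2P$.

\medskip\noindent
$(c)$ \emph{Energy inequalities} \cite[Theorem 4.1]{FH}. The operators $T^\pm(f)$ are bounded below for every vector field $f\geq0$. For real $F\in C_c^\infty(\RR)$,
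\begin{equation}\label{QEI}
T^\pm(F^2)\geq-\frac{c_\pm}{12\pi}\int F'^2 .
\end{equation}

\medskip\noindent
$(d)$ \emph{Modular theory} \cite{BGL,BDL}. Let $\Delta,J$ be the modular objects of $(M,\Omega)$. Then $J$ commutes with $L_0^\pm$, and $JT(f)J=T(\tilde f)$ for $f$ supported in $(-1,1)$. (This is PCT symmetry for the Virasoro subnet; it passes to $\B$ by Takesaki's theorem and the separating property of $\Omega$.) Put
\[
\sigma(a)=\Delta^{1/4}a\Omega,\qquad a\in M .
\]
Then $\sigma(M)$ is dense, $\sigma(a^*)=J\sigma(a)$, and $\|\sigma(a)\|^2\le\|a\Omega\|\,\|a^*\Omega\|$. Let $\delta_{s_+,s_-}$ implement $x^\pm\mapsto s_\pm x^\pm$. The identity of Buchholz, D'Antoni and Longo \cite[Section 3]{BDL}, applied to the two chiral M\"obius representations, gives
\begin{equation}\label{BDL}
\sigma(\delta_{s_+,s_-}a)=s_+^{L_0^+}s_-^{L_0^-}\sigma(a),\qquad 0<s_\pm\le1 .
\end{equation}
In particular $\sigma(\delta_sa)=s^K\sigma(a)$.

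\medskip
Our only additional assumption, in force throughout, is that \emph{$K$ has compact resolvent}. Operator inequalities are meant in the sense of forms, and $C$ denotes a constant which may change from line to line. Let $E_s$ be the spectral projection of $P$ for $(-\infty,s]$, and let $R=(1+P)^{-1}$.

\begin{lemma}\label{Tbounds}
Let $f\in C_c^\infty(\RR)$ be real.
\begin{itemize}
\item[$(i)$] There is $C$ such that $\sum_{j=1}^n\alpha_{x_j}(T(f))\le C(P+n)$ whenever the points $x_1,\dots,x_n$ have mutual distances at least $1$.
\item[$(ii)$] $T(f)^mE_1$ is everywhere defined and bounded for all $m\geq1$.
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ After splitting into a bounded number of subfamilies, we may assume that the translates $f_j$ of $f$ have disjoint supports. Put $\mu=\|f\|_\infty+1$ and $F=(\mu-\sum f_j)^{1/2}$, so that $\int F'^2\le Cn$. Take $\chi\in C_c^\infty(\RR)$ with $0\le\chi\le1$ and $\chi=1$ near $0$, and let $\chi_s=\chi(\cdot/s)$. For large $s$,
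\[
F^2=(F\chi_s)^2+\mu(1-\chi_s^2).
\]
The operator $T(1-\chi_s^2)$ is unitarily equivalent to $s^{-1}T(1-\chi^2)$, which is bounded below by $-C/s$. Together with \eqref{QEI} this gives $\mu P-\sum T(f_j)=T(F^2)\geq-Cn$.

$(ii)$ Consider the operators $X=T^+(f_1)+T^-(f_2)$ on $C^\infty(K)$, with real $f_i\in C_c^\infty(\RR)$. This class is stable under $i[P,\cdot\,]$. Applying $(c)$ to $\|f_i\|_\infty\pm f_i$ gives $\pm X\le C(1+P)$. Hence
\[
\|(1+P)^jX\psi\|\le C\|(1+P)^{j+2}\psi\|
\]
for $j=-1$, and then for all integers $j\geq-1$ by induction, using $(1+P)X=X(1+P)+[P,X]$. The claim follows because $C^\infty(K)$ is a core for all powers of $P$.
\end{proof}

For $a\in B(\cH)$, a Schwartz function $k$ and $g\in L^1(\RR)$ we put
\[
\|a\|_P=\|RaR\|,\qquad a_k=\int k(t)\,\alpha_{(t,0)}(a)\,dt,\qquad a[g]=\int g(x)\,\alpha_x(a)\,dx .
\]
From $[P,a_k]=ia_{k'}$ we get $a_kR^2=Ra_kR+iRa_{k'}R^2$, whence
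\begin{equation}\label{smear}
\|a_kR^2\|\le(\|k\|_1+\|k'\|_1)\,\|a\|_P .
\end{equation}
Since $D_s^*PD_s=P/s$, we also have
\begin{equation}\label{scale}
\|\delta_sa\|_P=\|(1+P/s)^{-1}a\,(1+P/s)^{-1}\|,
\end{equation}
and this is nondecreasing in $s$.

\section{Local energy bounds in conformal field theory}\label{S:local}

The algebra $M_2(M)$ acts in standard form on the space of $2\times2$ matrices with entries in $\cH$. Its natural cone $\mathcal P$ is the closure of the set of matrices $(\sigma(a_{ij}))$ with $(a_{ij})\geq0$. We refer to \cite{Ar} for the properties of natural cones.

\begin{definition}
An array $(A_{ij})_{i,j=1,2}$ of bounded operators on $\cH$ is \emph{reflection positive} if the map $(\xi_{ij})\mapsto(A_{ij}\xi_{ij})$ preserves $\mathcal P$.
\end{definition}

These arrays form a strongly closed convex cone, stable under entrywise products. For $y_1,y_2\in M$ the array $(y_iJy_jJ)$ is reflection positive, by the invariance property of the natural cone applied to ${\rm diag}(y_1,y_2)$. So is the array all of whose entries are $e^{-tK}$, $t\geq0$. This follows from \eqref{BDL}, because $\delta_{e^{-t}}$ is an endomorphism of $M$.

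\begin{lemma}\label{schwarz}
If $(A_{ij})$ is reflection positive, then $\|A_{12}\|^2\le\|A_{11}\|\,\|A_{22}\|$.
\end{lemma}
\begin{proof}
A unit vector $\xi$ can be written as $u\zeta$, where $u\in M$ is a partial isometry and $\zeta$ is a unit vector in the natural cone of $M$. With $y_1=u$ and $y_2=1$, the matrix $\xi_{ij}=y_iJy_jJ\zeta$ belongs to $\mathcal P$, its entries have norm at most $1$, and $\xi_{12}=\xi$. Do the same for a second unit vector $\eta$, and put $m_{ij}=(\eta_{ij},A_{ij}\xi_{ij})$. Scalar products of elements of $\mathcal P$ are nonnegative, so $\sum z_i\bar z_jm_{ij}\geq0$ for all $z_1,z_2\in\CC$. Therefore $|m_{12}|^2\le m_{11}m_{22}$.
\end{proof}

Fix $f_0\in C_c^\infty(\RR)$ with $0\le f_0\le h$ and $f_0=h$ on a neighbourhood of $[-1,1]$.

\begin{theorem}\label{localbound}
There is $b>0$ such that $T(f_0)+b\geq1$ and the following hold, with $R_0=(T(f_0)+b)^{-1}$.
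\begin{itemize}
\item[$(i)$] For $a\in M$ and $m>0$,
\[
\|R_0^m\,a\,R_0^m\|^2\le\|(1+K)^{-m}\,aJaJ\,(1+K)^{-m}\| .
\]
\item[$(ii)$] If $w\in M$ is selfadjoint and $2w\le1+K$, then $w\le T(f_0)+b$.
\end{itemize}
\end{theorem}
\begin{proof}
Put $f_1=h-f_0$. Then $\tilde f_1\geq0$ has compact support in $(-1,1)$, and $f_2=h-f_1-\tilde f_1$ is nonnegative. By $(c)$ we can choose $b_2\geq1$ with $T(f_2)+b_2\geq1$. Let $b_1=1$ and $b=(b_1+b_2)/2$.

For selfadjoint $w_1,w_2\in M$ and $t\geq0$, Trotter's formula shows that the array
\[
\exp\Big(-t\big(K-w_i-Jw_jJ+\tfrac12(b_i+b_j)\big)\Big)
\]
is reflection positive. Take $w_1=w$, any selfadjoint element of $M$, and $w_2=\min(T(\tilde f_1),n)$, which is bounded by $(c)$. As $n\to\infty$ the four generators converge from above, on the common core $D(K)$, to
\[
(G_{ij})=\begin{pmatrix}
1+K-w-JwJ & T(f_0)+b-w\\
T(\tilde f_0)+b-JwJ & T(f_2)+b_2
\end{pmatrix}.
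\]
These operators are bounded below by $(c)$. So the semigroups converge strongly, and $(e^{-tG_{ij}})$ is reflection positive.

If $2w\le1+K$, then also $2JwJ\le1+K$, hence $G_{11}\geq0$. Lemma \ref{schwarz} gives $\|e^{-tG_{12}}\|\le1$, which is $(ii)$.

Now let $w=0$. The same lemma gives $G_{12}\geq1$, and $G_{21}=JG_{12}J$. Integration against $t^{m-1}dt$ shows that $(G_{ij}^{-m})$ is reflection positive. With $y_1=a$ and $y_2=1$, so is $(G_{ij}^{-m}\,y_iJy_jJ\,G_{ij}^{-m})$. Lemma \ref{schwarz} applied to this array gives $(i)$.
\end{proof}

\begin{corollary}\label{extensive}
There is $C$ with the following properties.
\begin{itemize}
\item[$(i)$] Let $w_1,\dots,w_n\in M$ be selfadjoint with $w_j\le\eta(1+K)$, $\eta>0$, and let $x_1,\dots,x_n$ have mutual distances at least $1$. Then $\sum_j\alpha_{x_j}(w_j)\le C\eta(P+n)$.
\item[$(ii)$] For $a\in M$ and $\ell\geq r>0$,
\[
\int_0^\ell\alpha_x(\delta_r(a^*a))\,dx\le C\,\|a(1+K)^{-1/2}\|^2\,(r^2P+\ell).
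\]
\end{itemize}
\end{corollary}
\begin{proof}
Part $(i)$ combines Theorem \ref{localbound} $(ii)$ with Lemma \ref{Tbounds} $(i)$. For $r=1$, part $(ii)$ follows by taking $w_j=a^*a$ and $x_j=x+j-1$, and integrating over $0\le x\le1$. The general case follows by dilation.
\end{proof}

\section{Time-zero fields from primary vectors}\label{S:field}

We first show that the vector $\sigma(a)$ controls the behaviour of $\delta_\e a$, for small $\e$, in all states of bounded energy.

\begin{lemma}\label{compact}
For every $\eta>0$ there is $C_\eta$ such that
\[
\|E_1\,\delta_{1/4}(a)\,E_1\|\le\eta\|a\|_P+C_\eta\|\sigma(a)\|,\qquad a\in M .
\]
\end{lemma}
\begin{proof}
The left side is at most $4\|a\|_P$. So it suffices to show that $\|a_n\|_P\le1$ and $\sigma(a_n)\to0$ imply $\|E_1y_nE_1\|\to0$, where $y_n=\delta_{1/4}a_n$.

Choose a smooth $k\geq0$ supported in $(-1/4,1/4)$ with $\int k=1$, and put $x_n=(y_n)_k\in\B((-1/2,1/2))$. For $|t|<1/4$ the unitary $W=e^{itP}D_{1/4}$ fixes $\Omega$ and satisfies $WMW^*\subset M$. Thus $\|\Delta^{1/2}Wa\Omega\|=\|\Delta^{1/2}a\Omega\|$ for $a\in M$, and operator monotonicity of the square root gives $\|\sigma(WaW^*)\|\le\|\sigma(a)\|$. It follows that $\sigma(x_n)\to0$.

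By \eqref{smear}, the sequences $x_n(1+K)^{-2}$ and $x_n^*(1+K)^{-2}$ are bounded. Hence so is
\[
Y_n=(1+K)^{-2}\,x_nJx_nJ\,(1+K)^{-2}.
\]
Let $u_1,u_2\in\B((1/2,1))$. They commute with $x_n$ and $Jx_nJ$, so
\[
(u_1\Omega,x_nJx_nJu_2\Omega)=(\sigma(z_n^*),\sigma(x_n^*)),\qquad z_n=u_1^*u_2x_n .
\]
This tends to $0$, because $z_n\Omega$ and $z_n^*\Omega$ are bounded. Among the $u\in\B((1/2,1))$, those with $u\Omega\in D(K^2)$ give a total set of vectors $(1+K)^2u\Omega$. To see this, average operators from a smaller interval over $\Ad e^{itK}$ with smooth functions of small support, and use the cyclicity of $\Omega$. Therefore $Y_n\to0$ weakly.

As $(1+K)^{-1}$ is compact, $(1+K)^{-1}Y_n(1+K)^{-1}\to0$ in norm. Theorem \ref{localbound} $(i)$ gives $\|R_0^3x_nR_0^3\|\to0$, and Lemma \ref{Tbounds} $(ii)$ then gives $\|E_1x_nE_1\|\to0$.

Finally, $\hat k(p)=\int k(t)e^{ipt}dt$ has no zero in $[-2,2]$. Choose a Schwartz function $l$ with $\hat l\hat k=1$ near $[-1,1]$. Then $E_1y_nE_1=(E_1x_nE_1)_l$, which tends to $0$ in norm.
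\end{proof}

Let $M_\nu$ be the set of $a\in M$ such that $\sigma(a)$ lies in the spectral subspace of $K$ for $[\nu,\infty)$. It is a selfadjoint linear space.

\begin{proposition}\label{decay}
For $0<\nu<1$ there is $C$ such that
\[
\|\delta_\e a\|_P\le C\min(1,\e^\nu)\,\|a\|,\qquad a\in M_\nu,\ \e>0 .
\]
\end{proposition}
\begin{proof}
For $0<s\le1$ the function $(1+p)/(1+p/s)$ is at most $1$ for $p\geq0$, and at most $2s$ for $p\geq1$. By \eqref{scale},
\[
\|\delta_sy\|_P\le\|E_1yE_1\|+4s\|y\|_P .
\]
Fix $0<q<1/4$ with $17q\le q^\nu/2$. Taking $s=4q$, $y=\delta_{1/4}a$, and $\eta=q$ in Lemma \ref{compact}, we get
\[
\|\delta_qa\|_P\le\tfrac12q^\nu\|a\|_P+C\|\sigma(a)\|,\qquad a\in M .
\]
If $a\in M_\nu$, then $\|\sigma(\delta_{q^j}a)\|\le q^{j\nu}\|a\|$ by \eqref{BDL}. So the numbers $n_j=q^{-j\nu}\|\delta_{q^j}a\|_P$ satisfy $n_{j+1}\le n_j/2+C\|a\|$, and are bounded by a multiple of $\|a\|$. Monotonicity in $\e$ completes the proof, the case $\e\geq1$ being trivial.
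\end{proof}

Integration over space improves the matrix elements between very different energies. The next lemma is an adaptation of an argument of Buchholz \cite{Bu}.

\begin{lemma}\label{buchholz}
There is $C$ such that, for $r>0$, $y\in\B((-r,r))$ and $g\in L^1\cap L^2$,
\[
\|E_{1/4}\,y[g]\,(E_1-E_{1/2})\|\le C(1+r)^{1/2}\|y\|_P\|g\|_2 .
\]
\end{lemma}
\begin{proof}
Take a Schwartz function $k$ with $\hat k=1$ near $[-1,-1/4]$ and $\hat k$ supported in $[-2,-1/8]$. On the left side we may replace $y[g]$ by $X=y_k[g]$. Since $XE_s=E_{s-1/8}XE_s$, for $s\le1$ we have
\[
\|XE_s\|^2\le\|X^*E_{s-1/8}\|^2\le\|XE_{s-1/8}\|^2+\|E_1[X,X^*]E_1\| .
\]
As $E_s=0$ for $s<0$, iteration gives
\[
\|XE_1\|^2\le9\,\|g\|_2^2\int\|E_1[\alpha_x(y_k),(y_k)^*]E_1\|\,dx .
\]
By \eqref{smear} the integrand is at most $C\|y\|_P^2$. For $s\geq1$ choose a smooth $k_s$ supported in $[-s,s]$ with $\|k-k_s\|_1+\|k'-k_s'\|_1\le Cs^{-2}$. If $|x|=2(r+s)$, the commutator vanishes by locality when $k$ is replaced by $k_s$. So for such $x$ the integrand is at most $Cs^{-2}\|y\|_P^2$, again by \eqref{smear}. The integral is therefore at most $C(1+r)\|y\|_P^2$.
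\end{proof}

\begin{proposition}\label{formbound}
For $0<\nu<1$ there is $C$ such that
\[
\|R^{1/2}(\delta_\e a)[g]\,R^{1/2}\|\le C\e^\nu\|a\|\,(\|g\|_1+\|g\|_2),\qquad a\in M_\nu,\ 0<\e\le1 .
\]
\end{proposition}
\begin{proof}
Let $\|a\|=1$, $y=\delta_\e a$ and $m_j=\min(1,(2^j\e)^\nu)$. Put $Q_0=E_1$ and $Q_j=E_{2^j}-E_{2^{j-1}}$ for $j\geq1$. After conjugation by $D_{2^j}$, Proposition \ref{decay} and Lemma \ref{buchholz} give
\begin{align*}
\|E_{2^j}\,y[g]\,E_{2^j}\|&\le Cm_j\|g\|_1,\\
\|E_{2^{j-2}}\,y[g]\,Q_j\|&\le Cm_j(1+2^j\e)^{1/2}\,2^{-j/2}\|g\|_2\qquad(j\geq2).
\end{align*}
The same bounds hold for $y[g]^*$. Use the first for the blocks $Q_iy[g]Q_j$ with $|i-j|\le1$, and the second for the others. Since $\|R^{1/2}Q_j\|\le2^{(1-j)/2}$, the norm in question is at most $C(\|g\|_1+\|g\|_2)$ times
\[
\sum_{j\geq0}m_j2^{-j}(1+2^j\e)^{1/2}\le C\e^\nu\sum_{j\geq0}2^{j(\nu-1)}+C\e^{1/2}\sum_{2^j\e>1}2^{-j/2}\le C\e^\nu .\qedhere
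\]
\end{proof}

From now on we fix a nonzero vector $\phi\in\cH$ such that
\begin{equation}\label{primary}
L_0^+\phi=L_0^-\phi=\tfrac d2\,\phi,\qquad J\phi=\phi,\qquad 0<d<1 .
\end{equation}
Such a vector is automatically primary. Every joint eigenspace of $L_0^\pm$ is spanned by $J$-invariant vectors. We also fix $\nu\in(d,1)$ such that $K$ has no eigenvalue in $(d,\nu)$.

\begin{definition}
A \emph{representative} of $\phi$ is a selfadjoint element $A$ of some $\B(O)$ such that the operators $\Phi_\e=\e^{-d}\delta_\e A$ satisfy $\sigma(\Phi_\e)\to\phi$ as $\e\to0$.
\end{definition}

Let $\Pi$ be the spectral projection of $K$ for $[0,d]$. By \eqref{BDL}, the condition means that $\Pi\sigma(\Phi_\e)=\phi$ as soon as $\Phi_\e\in M$. Since $\Pi$ has finite rank and $\sigma(M)$ is dense, there is $a\in M$ with $\Pi\sigma(a)=\phi$, and then $(a+a^*)/2$ is a representative. Unless stated otherwise, $A$ is a fixed representative in $M$. Note that $\omega_0(A)=0$.

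The difference of two representatives in $M$ belongs to $M_\nu$. If $A$ is a representative, so is $s^{-d}\delta_sA$ for $s>0$. By \eqref{BDL} and \eqref{primary}, so is $\alpha_\Lambda(A)$ for every boost $\Lambda$.

\begin{theorem}\label{field}
Let $g$ be real and measurable, with $|g|\le1$ and support in an interval of length $\ell\geq1$. Then $\Phi_\e[g]$ converges, as $\e\to0$, to a form $\Phi[g]$ on $D(P^{1/2})$, and
\begin{equation}\label{conv}
\pm(\Phi[g]-\Phi_\e[g])\le C\e^{\nu-d}(P+\ell),\qquad 0<\e\le1/2 .
\end{equation}
For every $\eta>0$,
\begin{equation}\label{stab}
\pm\Phi[g]\le\eta P+C_\eta\ell,\qquad\pm\Phi_\e[g]\le\eta P+C_\eta\ell .
\end{equation}
The constants do not depend on $g$, $\ell$ or $\e$. Any other representative gives the same limit, with the same estimates for small $\e$.
\end{theorem}
\begin{proof}
For $1/2\le s\le1$ we have $\Phi_{s\e}-\Phi_\e=\e^{-d}\delta_\e(s^{-d}\delta_sA-A)$, and the operator in brackets lies in a bounded subset of $M_\nu$. Suppose first that $g$ is supported in $[-1/2,1/2]$. Proposition \ref{formbound} and a geometric sum give, for $\e'\le\e\le1/2$,
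\[
\pm(\Phi_{\e'}[g]-\Phi_\e[g])\le C\e^{\nu-d}(1+P)\le2C\e^{\nu-d}(1+K).
\]
The left side belongs to $M$. Cutting a general $g$ into pieces of unit length and applying Corollary \ref{extensive} $(i)$, we obtain the bound $C\e^{\nu-d}(P+\ell)$. This proves convergence and \eqref{conv}.

For \eqref{stab}, apply \eqref{conv} with a small fixed $\e_0$ and use $\|\Phi_\e[g]\|\le\e_0^{-d}\|A\|\ell$ for $\e\geq\e_0$. For the last statement, rescale the other representative into $M$ and apply Proposition \ref{formbound} to its difference with $A$.
\end{proof}

By \eqref{stab} and the KLMN theorem \cite{RS}, for real $g\in C_c^\infty(\RR)$ and $|v|<1$ the form sum
\[
H_v(g)=P_v+\Phi[g]
\]
is selfadjoint and bounded below, with form domain $D(P^{1/2})$. By \eqref{conv} it is the norm resolvent limit of $P_v+\Phi_\e[g]$. The definition of $\Phi_\e$ also gives
\begin{equation}\label{dil}
D_s^*\,\Phi[g(\cdot/s)]\,D_s=s^{1-d}\,\Phi[g].
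\end{equation}
The following proposition will show that the perturbation has an effect.

\begin{proposition}\label{nonzero}
There are an interval $I$, a function $g\in C_c^\infty(\RR)$ equal to $1$ near $\overline I$, and a selfadjoint $y\in\B(I)$, norm smooth under time translations, such that $\im(\Omega,\Phi[g]\,y\Omega)\neq0$.
\end{proposition}
\begin{proof}
As in the previous proof, Proposition \ref{decay} shows that $R\Phi_\e\Omega$ has a limit, independent of the representative. This limit is nonzero. Otherwise
\[
(\Delta^{-1/4}z\Omega,\phi)=\lim_{\e\to0}(z\Omega,\Phi_\e\Omega)=0
\]
for all $z\in M'$ with $z\Omega\in D(P)$. Such $z$ are strongly$^*$ dense in $M'$, as one sees by time smearing, and $\phi$ would vanish.

Write $\Phi_\e(F)=\int F(p)\alpha_p(\Phi_\e)\,d^2p$ for $F\in C_c^\infty(\RR^2)$. Then $\Phi_\e(F)\Omega$ converges to a vector $\Phi(F)\Omega$. The spectral measure of the resulting two-point function is nonzero, supported in the forward cone, Lorentz invariant, and homogeneous of degree $2d$. So it is a positive multiple of $(p^2)^{d-1}d^2p$ on the cone. The imaginary part of the two-point function is then a nonzero multiple of
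\[
\sin(\pi d)\,{\rm sgn}(t)\,(t^2-x^2)_+^{-d}.
\]

Take nonzero test functions $F\geq0$ supported in $\{t>0\}$ and $k\geq0$ supported in $(-1,0)$. Choose $I$ so that $\alpha_{(-t,0)}(\Phi_\e(F))\in\B(I)$ for $-1<t<0$ and $\e\le1$, and $g\geq0$ equal to $1$ near $\overline I$. Then $\im(\Phi(k\otimes g)\Omega,\Phi(F)\Omega)\neq0$, and this remains true with $\Phi_\e(F)$ in place of $\Phi(F)$ for some $\e$. So $y=\alpha_{(-t,0)}(\Phi_\e(F))$ has the required property for some $t\in(-1,0)$.
\end{proof}

\section{Local nets from relevant fields}\label{S:net}

Let $G$ be a real, bounded, measurable function on $\RR^2$ with compact support. The operators
\[
V(t)=\int G(t,x)\,\alpha_{(t,x)}(\Phi_\e)\,dx
\]
are bounded, so the Dyson series defines a unitary
\[
S_\e(G)={\rm T}\exp\Big(-i\int V(t)\,dt\Big).
\]
It belongs to the von Neumann algebra generated by the $\alpha_p(\Phi_\e)$ with $p$ in the support of $G$. We write $X_\e\approx Y_\e$ if $\|X_\e-Y_\e\|\to0$ as $\e\to0$. An \emph{achronal curve} is the graph $t=\gamma(x)$ of a $1$-Lipschitz function on $\RR$.

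\begin{lemma}\label{causal}
The following hold for any representative $A$.
\begin{itemize}
\item[$(i)$] If $G_1$ vanishes below an achronal curve and $G_2$ vanishes above it, then $S_\e(G_1+G_2)\approx S_\e(G_1)S_\e(G_2)$.
\item[$(ii)$] If $L$ is a Poincar\'e transformation with linear part $\Lambda$, then $\alpha_L(S_\e(G))\approx S'_\e(G\circ L^{-1})$, where $S'_\e$ is defined by the representative $\alpha_\Lambda(A)$.
\end{itemize}
\end{lemma}
\begin{proof}
For arbitrary $G_1,G_2$, let $U_1(t),U_2(t)$ be the ordered exponentials up to time $t$. The generator of $U_1U_2$ is $V_1+U_1V_2U_1^*$, and $\|[U_1(t),V_2(t)]\|\le\int_{s<t}\|[V_1(s),V_2(t)]\|\,ds$. Therefore
\begin{multline}\label{reorder}
\|S_\e(G_1+G_2)-S_\e(G_1)S_\e(G_2)\|\\
\le\iint_{t_p<t_q}|G_1(p)G_2(q)|\,\|[\alpha_p(\Phi_\e),\alpha_q(\Phi_\e)]\|\,d^2p\,d^2q .
\end{multline}
The commutator has norm at most $C\e^{-2d}$, and vanishes unless
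\begin{equation}\label{close}
|x_q-x_p|\le t_q-t_p+C\e .
\end{equation}

$(i)$ Here $t_p\geq\gamma(x_p)$ and $t_q\le\gamma(x_q)$. By \eqref{close} and the Lipschitz condition,
\[
(t_p-\gamma(x_p))+(\gamma(x_q)-t_q)\le C\e .
\]
So both points lie within $C\e$ of the curve. The contributing pairs have measure $O(\e^2)$, and \eqref{reorder} is $O(\e^{2-2d})$.

$(ii)$ Cut $G$ into horizontal slices $G_j$ of width $\rho$, and put $F_j=G_j\circ L^{-1}$. Then $S_\e(G)=\prod S_\e(G_j)$, with later slices on the left. The Dyson series of $\alpha_L(S_\e(G_j))$ and $S'_\e(F_j)$ agree to first order. At fixed $\e$ these operators thus differ by $O(\rho^2)$, and $\prod S'_\e(F_j)\to\alpha_L(S_\e(G))$ in norm as $\rho\to0$.

Next compare $\prod S'_\e(F_j)$ with $S'_\e(\sum F_j)$ by iterating \eqref{reorder}. The pairs which occur have $t_p<t_q$, but are in the opposite order in the moving frame. If $v$ is the velocity of $\Lambda$, this implies $t_q-t_p\le|v|\,|x_q-x_p|$. Together with \eqref{close} it gives $|p-q|\le C\e$. The error is again $O(\e^{2-2d})$, uniformly in $\rho$.
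\end{proof}

For an achronal curve $\gamma$, let $S_\e(G;\gamma)=S_\e(G\,1_{\{t<\gamma(x)\}})$. Applying Lemma \ref{causal} $(i)$ to the curve $\min(\gamma,\gamma')$, we get
\begin{equation}\label{between}
S_\e(G;\gamma)\,S_\e(G;\gamma')^*\approx S_\e(G\,1_{\{\gamma'<t<\gamma\}})\,S_\e(G\,1_{\{\gamma<t<\gamma'\}})^* .
\end{equation}

\begin{proposition}\label{Smatrix}
Let $G\in C_c^\infty(\RR^2)$ be real and let $\Sigma$ be a spacelike straight line. Then $S_\e(G;\Sigma)$ converges strongly to a unitary $S(G;\Sigma)$, independent of the representative, and
\[
\alpha_L(S(G;\Sigma))=S(G\circ L^{-1};L\Sigma)
\]
for every Poincar\'e transformation $L$.
\end{proposition}
\begin{proof}
First let $\Sigma=\Sigma_0$. Put $G_t=G(t,\cdot)$, and let $U_\e(t,s)$ be the propagator of $H_\e(t)=P+\Phi_\e[G_t]$. Then $S_\e(G;\Sigma_0)=U_\e(0,-t_0)e^{it_0P}$ for large $t_0$.

The perturbation is bounded and smooth in norm. So $U_\e$ preserves $D(P)$, and the expectation of $H_\e(t)$ along a solution has as derivative the expectation of $\Phi_\e[\partial_tG_t]$. By \eqref{stab} and Gronwall's lemma,
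\begin{equation}\label{energy}
\|R^{-1/2}U_\e(t,s)R^{1/2}\|\le C,\qquad|t|,|s|\le t_0,
\end{equation}
uniformly in $\e$. Duhamel's formula, \eqref{energy} and \eqref{conv} show that
\[
\|R^{1/2}(U_\e(t,s)-U_{\e'}(t,s))R^{1/2}\|\to0\qquad(\e,\e'\to0).
\]
Since $\|\xi\|^2\le\|R^{1/2}\xi\|\,\|R^{-1/2}\xi\|$, a second use of \eqref{energy} shows that $U_\e(t,s)$ converges strongly. So does its adjoint $U_\e(s,t)$, hence the limit is unitary. The same comparison applies to two different representatives.

Every spacelike line has the form $L\Sigma_0$. The remaining statements now follow from Lemma \ref{causal} $(ii)$.
\end{proof}

Put
\[
W_G(\Sigma,\Sigma')=S(G;\Sigma)\,S(G;\Sigma')^* .
\]
These unitaries are Poincar\'e covariant and satisfy $W_G(\Sigma,\Sigma')W_G(\Sigma',\Sigma'')=W_G(\Sigma,\Sigma'')$. By \eqref{between}, $W_G(\Sigma,\Sigma')$ depends only on the values of $G$ between the two lines. It is therefore also defined for $G(t,x)=g(x-vt)$, with $g\in C_c^\infty(\RR)$ and $|v|<1$. In that case $V(t)=e^{itP_v}\Phi_\e[g]e^{-itP_v}$, and we obtain
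\begin{equation}\label{static}
W_G(\Sigma_0+(t,0),\Sigma_0)=e^{itP_v}e^{-itH_v(g)} .
\end{equation}

For a double cone $O$, let $\Sigma_O$ be the line through its left and right corners.

\begin{proposition}\label{embed}
If $O_1\subset O_2$, then $\Ad W_G(\Sigma_{O_2},\Sigma_{O_1})$ maps $\B(O_1)$ into $\B(O_2)$. Its restriction to $\B(O_1)$ depends only on the values of $G$ in $O_2$.
\end{proposition}
\begin{proof}
Let $l_i,r_i$ be the left and right corners of $O_i$. Let $\gamma$ follow $\Sigma_{O_2}$ up to $l_2$, pass by straight segments through $l_1,r_1,r_2$, and then follow $\Sigma_{O_2}$ again. This curve is achronal. The region between $\gamma$ and $\Sigma_{O_1}$ lies in the closure of the spacelike complement of $O_1$. The region between $\gamma$ and $\Sigma_{O_2}$ lies in $\overline{O_2}$.

By \eqref{between}, $W_G(\Sigma_{O_2},\Sigma_{O_1})$ is the strong limit of products of unitaries $X_\e Y_\e$ of the following kind. The operator $X_\e$ depends only on $G|_{O_2}$ and is localised within $O(\e)$ of $O_2$. If $\overline{O_0}\subset O_1$, then $Y_\e$ commutes with $\B(O_0)$ for small $\e$. So the image of $a\in\B(O_0)$ is $\lim X_\e aX_\e^*$. Both claims follow from the continuity properties in $(a)$.
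\end{proof}

Now fix a coupling $\lambda\in\RR$. Denote by $\iota_{O_2,O_1}$ the normal embedding of Proposition \ref{embed}, for any $G$ equal to $\lambda$ on $O_2$. Then
\begin{equation}\label{system}
\iota_{O_3,O_2}\,\iota_{O_2,O_1}=\iota_{O_3,O_1},\qquad\alpha_L\,\iota_{O_2,O_1}=\iota_{LO_2,LO_1}\,\alpha_L,
\end{equation}
and $\iota_{O_2,O_1}$ is the ordinary inclusion if $\Sigma_{O_1}=\Sigma_{O_2}$. The perturbed theory thus has the same local algebras as $\B$, with different embeddings.

Let $\gA$ be the norm closure of $\bigcup_I\B(I)$. The map $\iota_O=\iota_{O_I,O}:\B(O)\to\gA$ does not depend on the choice of $I$ with $O\subset O_I$. We define
\[
\A(O)=\iota_O(\B(O)).
\]

\begin{theorem}\label{net}
The algebras $\A(O)$ form an isotonous and local net, with $\A(O_I)=\B(I)$. There is an action $\tau$ of the Poincar\'e group on $\gA$ such that $\tau_L(\A(O))=\A(LO)$ and $\tau_{(0,x)}=\alpha_x$. For $a\in\B(I)$ and $|v|<1$,
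\begin{equation}\label{dyn}
\tau_{(t,vt)}(a)=e^{itH_v(g)}\,a\,e^{-itH_v(g)}
\end{equation}
whenever $g=\lambda$ on $I+[-2|t|,2|t|]$.
\end{theorem}
\begin{proof}
Isotony follows from \eqref{system}. The same relations show that $\tau_L\iota_O=\iota_{LO}\alpha_L$ defines an action by automorphisms, and that $\tau_{(0,x)}=\alpha_x$.

Two spacelike separated double cones are contained in double cones based on disjoint intervals of one horizontal line. After a translation we may assume that this line is $\Sigma_0$, and locality follows from that of $\B$.

Finally, $O_I+(t,vt)$ is contained in the double cone with base $I+[-2|t|,2|t|]$, on which the function $(t',x)\mapsto g(x-vt')$ equals $\lambda$. So \eqref{dyn} follows from \eqref{static}.
\end{proof}

\section{Vacuum states from minimal energy density}\label{S:vac}

In this section $\lambda\neq0$. We begin by comparing the Hamiltonians of different frames.

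\begin{lemma}\label{frames}
Let $|v|<1$, $\kappa=(1-v^2)^{1/2}$ and $\Lambda(t,x)=\kappa^{-1}(t+vx,x+vt)$. For real $g\in C_c^\infty(\RR)$ put $G(t,x)=g(x)$, $\Sigma=\Lambda\Sigma_0$ and $Z=U(\Lambda)^*W_G(\Sigma,\Sigma_0)$. Then
\begin{gather}
W_G(\Sigma+(s,0),\Sigma_0)=e^{isP}\,U(\Lambda)\,Z\,e^{-isH_0(g)},\label{slices}\\
ZH_0(g)Z^*=\kappa^{-1}H_{-v}(g(\cdot/\kappa)).\label{iso}
\end{gather}
\end{lemma}
\begin{proof}
Factor the left side of \eqref{slices} through the line $\Sigma_0+(s,0)$. Since $G$ is invariant under time translations, covariance and \eqref{static} give \eqref{slices}.

Now factor it through $\Sigma$. We have $G\circ\Lambda(t,x)=g((x+vt)/\kappa)$ and $\Lambda^{-1}(s,0)=\kappa^{-1}(s,-vs)$. Covariance and \eqref{static} show that the same operator equals
\[
e^{isP}\,U(\Lambda)\,\exp\big(-is\kappa^{-1}H_{-v}(g(\cdot/\kappa))\big)\,Z .
\]
Comparison of the two expressions gives \eqref{iso}.
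\end{proof}

Call $(g_n,\ell_n)$ a \emph{cutoff sequence} if $\ell_n\to\infty$ and the $g_n$ are real smooth functions with $|g_n|\le|\lambda|$, equal to $\lambda$ on $[0,\ell_n]$, and supported in intervals of length $\ell_n+o(\ell_n)$. Let $\epsilon_0$ be the infimum, over all cutoff sequences, of
\[
\liminf_n\ \ell_n^{-1}\inf{\rm sp}\,H_0(g_n).
\]
It is finite by \eqref{stab}, and it is attained by a diagonal argument. The class of cutoff sequences is invariant under fixed dilations. Hence \eqref{iso} gives, for every cutoff sequence,
\begin{equation}\label{allframes}
\liminf_n\ \ell_n^{-1}\inf{\rm sp}\,H_v(g_n)\geq\epsilon_0,\qquad|v|<1 .
\end{equation}

\begin{lemma}\label{negative}
The minimal energy density $\epsilon_0$ is strictly negative.
\end{lemma}
\begin{proof}
Take $I,g,y$ from Proposition \ref{nonzero}. The vector $e^{isy}\Omega$ is differentiable in $s$ in the graph norm of $P$. So, for a small $s$ of suitable sign, $u=e^{isy}$ satisfies $\lambda(u\Omega,\Phi[g]u\Omega)<0$. By \eqref{dil}, the expectation of $H_0(\lambda g(\cdot/r))$ in $\delta_r(u)\Omega$ is
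\[
r^{-1}(u\Omega,Pu\Omega)+r^{1-d}\lambda(u\Omega,\Phi[g]u\Omega).
\]
Fix $r$ so large that this number is negative.

Place translates $u_j$ of $\delta_r(u)$ inside $[0,\ell_n]$, with unit gaps between their intervals and at the two ends. The operator $u_j^*[P+\Phi_\e[g_n],u_j]$ is bounded, is localised within $2\e$ of the $j$-th interval, and involves only the values of $g_n$ there. Hence the energy of $\prod u_j\Omega$ is the sum of the individual energies. Letting $\e\to0$, we obtain a negative energy proportional to the number of translates, and this number is of order $\ell_n$.
\end{proof}

A cutoff sequence together with unit vectors $\psi_n\in D(P^{1/2})$ will be called \emph{minimising} if, for some $|v|<1$,
\begin{equation}\label{minimising}
\ell_n^{-1}(\psi_n,H_v(g_n)\psi_n)\to\epsilon_0 .
\end{equation}

\begin{lemma}\label{allv}
A minimising sequence satisfies \eqref{minimising} for every $|v|<1$. Moreover $\limsup\ell_n^{-1}(\psi_n,P\psi_n)\le C_0$, where $C_0$ does not depend on the sequence.
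\end{lemma}
\begin{proof}
The left side of \eqref{minimising} is affine in $v$. By \eqref{allframes} its lower limit is at least $\epsilon_0$ for all $v\in(-1,1)$, and it tends to $\epsilon_0$ at one point of this open interval. So it tends to $\epsilon_0$ at every point. For the second claim take $v=0$ and use $H_0(g_n)\geq P/2-C\ell_n$, which holds for large $n$ by \eqref{stab}.
\end{proof}

Let $\gA_v$ be the set of $a\in\bigcup_I\B(I)$ such that $t\mapsto\tau_{(t,vt)}(a)$ is norm differentiable, and let $\dot a$ be the derivative at $0$. We consider the following conditions on a state $\omega$ of $\gA$.
\begin{itemize}
\item[(V1)] $\omega(\delta_r(a^*a))\le C_1r^2\,\|a(1+K)^{-1/2}\|^2$ for $a\in M$ and $r\geq1$.
\item[(V2)] $\im\omega(a^*\dot a)\geq0$ for $|v|<1$ and $a\in\gA_v$.
\item[(V3)] For $0<\e'\le\e\le1/2$,
\[
|\omega(\Phi_\e-\Phi_{\e'})|\le C_1\e^{\nu-d},\qquad\lambda\,\omega(\Phi_\e)\le\epsilon_0+C_1\e^{\nu-d}.
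\]
\end{itemize}
They define a weak$^*$ compact convex set $\V$. Condition (V2) in the next lemma is the analogue of the fact that states of minimal mean energy of a spin system are ground states \cite{BKR}.

\begin{lemma}\label{limits}
There is a choice of $C_1$ such that, for every minimising sequence, all weak$^*$ limit points of the states
\[
a\mapsto\ell_n^{-1}\int_0^{\ell_n}(\psi_n,\alpha_x(a)\psi_n)\,dx
\]
belong to $\V$.
\end{lemma}
\begin{proof}
Let $\omega$ be a limit point. Condition (V1) follows from Corollary \ref{extensive} $(ii)$ and Lemma \ref{allv}. Condition (V3) follows from \eqref{conv} and Lemma \ref{allv}, because $\Phi[g_n]\le H_0(g_n)$ and, at fixed $\e$, the norm of $\Phi_\e[g_n-\lambda1_{[0,\ell_n]}]$ is $o(\ell_n)$.

For (V2) let $a\in\gA_v\cap\B(I)$. For small $s>0$ put $y_1=sa$ and $y_0=(1-s^2a^*a)^{1/2}$. These operators belong to $\gA_v\cap\B(I)$ and satisfy $\sum y_m^*y_m=1$. Hence
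\[
z=-i\sum_my_m^*\dot y_m
\]
is selfadjoint, and it belongs to $\B(I)$ by $(a)$. If $g=\lambda$ near $\overline I$, then \eqref{dyn} shows that $y_m$ preserves the domain of $H_v(g)$ and that
\[
\sum_my_m^*H_v(g)y_m=H_v(g)+z .
\]

Let $q$ exceed the length of $I$. Apply this operation successively in all the intervals $I+x+jq$, with $j$ an integer, whose closures lie in $(0,\ell_n)$. Each operation preserves lower bounds, and fixes the terms produced by the others. Therefore
\[
H_v(g_n)+\sum_j\alpha_{x+jq}(z)\geq\inf{\rm sp}\,H_v(g_n).
\]
Take the expectation in $\psi_n$, integrate over $0\le x\le q$, and divide by $\ell_n$. By \eqref{allframes} and Lemma \ref{allv} we get $\omega(z)\geq0$. Since $\dot y_0$ is selfadjoint, and $\dot y_0$ and $y_0-1$ are $O(s^2)$,
\[
\omega(z)=s^2\im\omega(a^*\dot a)+O(s^4).
\]
This proves (V2).
\end{proof}

\begin{proposition}\label{invariant}
$\V$ contains a Poincar\'e invariant state.
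\end{proposition}
\begin{proof}
Choose a minimising sequence, and put $G_n(t,x)=g_n(x)$ and $N_n=[0,\ell_n^2]\times[0,\ell_n]$. For a double cone $O$ and $a\in\B(O)$ define
\[
\omega_O(a)=\lim_n\ell_n^{-3}\int_{N_n}\big(\psi_n,\Ad W_{G_n}(\Sigma_0,\Sigma_O+p)(\alpha_pa)\,\psi_n\big)\,d^2p,
\]
where the limit is taken along a fixed free ultrafilter. For all but a vanishing fraction of the points $p\in N_n$, we have $G_n=\lambda$ on $O+p$. Hence $\omega_{O_2}\iota_{O_2,O_1}=\omega_{O_1}$, and there is a state $\omega_1$ of $\gA$ with $\omega_1\iota_O=\omega_O$. It is translation invariant, because a fixed translation changes $N_n$ by a set of measure $o(\ell_n^3)$.

Let $\Lambda$ be a boost as in Lemma \ref{frames}, and let $a\in\B(I)$. Then $\omega_1(\tau_\Lambda a)=\omega_{\Lambda O_I}(\alpha_\Lambda a)$. Up to a set of measure $O(\ell_n^2)$, the rectangle $N_n$ consists of the points $(s,0)+\Lambda(0,x)$ with $0\le s\le\ell_n^2$ and $0\le x\le\kappa\ell_n$. So \eqref{slices} gives
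\[
\omega_1(\tau_\Lambda a)=\lim_n\frac1{\ell_n^2}\int_0^{\ell_n^2}ds\ \frac1{\kappa\ell_n}\int_0^{\kappa\ell_n}(\psi_{n,s},\alpha_x(a)\psi_{n,s})\,dx,
\]
where $\psi_{n,s}=Z_ne^{-isH_0(g_n)}\psi_n$ and $Z_n$ is the unitary of Lemma \ref{frames} for $g_n$.

By \eqref{iso}, the cutoff sequence $(g_n(\cdot/\kappa),\kappa\ell_n)$ with the vectors $\psi_{n,s_n}$ is minimising for every choice of the $s_n$. By Lemma \ref{limits}, each of the inequalities defining $\V$ then holds for the inner average, up to an error which tends to $0$ uniformly in $s$. Thus $\omega_1\tau_\Lambda\in\V$ for every boost $\Lambda$. All these states are translation invariant. Averaging them with an invariant mean on the group of boosts gives the required state.
\end{proof}

We can now collect our results.

\begin{theorem}\label{main}
Let $\B$ be a two-dimensional conformal net whose conformal Hamiltonian has compact resolvent. Let $\phi$ be a nonzero real scalar primary vector of dimension $0<d<1$, as in \eqref{primary}, and let $\lambda\neq0$ be real. Then the local, Poincar\'e covariant net $(\A,\tau)$ of Theorem \ref{net}, whose dynamics is locally generated by $P+\lambda\int\Phi(0,x)\,dx$, has a state $\omega$ with the following properties.
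\begin{itemize}
\item[$(i)$] $\omega$ is Poincar\'e invariant and normal on every $\A(O)$.
\item[$(ii)$] In the GNS representation of $\omega$, the action $\tau$ is implemented by a strongly continuous unitary representation. Its energy-momentum spectrum lies in the closed forward light cone.
\item[$(iii)$] For $a_1,\dots,a_m\in\bigcup_I\B(I)$ and $p_1,\dots,p_m\in\RR^2$,
\[
\lim_{s\to0}\omega\big(\tau_{sp_1}(\delta_sa_1)\cdots\tau_{sp_m}(\delta_sa_m)\big)=\omega_0\big(\alpha_{p_1}(a_1)\cdots\alpha_{p_m}(a_m)\big).
\]
\item[$(iv)$] The limit $\omega(\Phi)=\lim_{\e\to0}\omega(\Phi_\e)$ exists and $\lambda\,\omega(\Phi)<0$, whereas $\omega_0(\Phi_\e)=0$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\omega$ be given by Proposition \ref{invariant}.

$(i)$ Since $(1+K)^{-1/2}$ is compact, the right side of (V1) tends to $0$ along bounded nets which converge strongly to $0$. So $\omega$ is normal on each $\B((-r,r))$, hence on each $\A(O)$.

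$(ii)$ By $(i)$ the GNS space is separable. Let $a\in\B(I)$ and let $L$ vary in a compact set. Then
\[
\tau_L(a)=\Ad W_G(\Sigma_0,L\Sigma_0)(\alpha_La)
\]
with a fixed $G$, and this operator lies in a fixed local algebra. As a function of $L$ it is a pointwise limit of a sequence of strongly continuous functions. The canonical unitary implementation of $\tau$ is therefore weakly measurable, hence strongly continuous.

The vectors coming from $\gA_v$ form a dense subspace of the domain of the generator of the translations $(t,vt)$, and this subspace is invariant under these translations. So it is a core, and by (V2) the generator is positive. This holds for all $|v|<1$, which is the spectrum condition.

$(iii)$ Let $a\in\B(I)$. By \eqref{dyn} and \eqref{dil},
\[
\delta_s^{-1}\tau_{(st,sx)}\delta_s(a)=\Ad e^{itH_0(s^{2-d}g)}(\alpha_xa),
\]
where $g$ is a fixed function equal to $\lambda$ on a large interval. As $s\to0$ this converges strongly to $\alpha_{(t,x)}(a)$, within a fixed local algebra.

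It remains to note that the norm of $\omega-\omega_0$ on $\B((-r,r))$ tends to $0$ with $r$. This is Roberts' argument \cite{Ro}. If $x_r$ lies in the unit ball of $\B((-r,r))$, every weak limit point of $x_r$ is a scalar by $(a)$, and the normal functional $\omega-\omega_0$ vanishes on scalars.

$(iv)$ This follows from (V3) and Lemma \ref{negative}.
\end{proof}

\begin{corollary}
Let $\B$ be the diagonal minimal model with central charge $1-6/(m(m+1))$, $m\geq3$. For every nonzero coupling, the conclusions of Theorem \ref{main} hold for the perturbation by any primary field $\Phi_{r,s}$ with $0<h_{r,s}<1/2$. In particular they hold for $\Phi_{1,2}$, and for $\Phi_{2,1}$ if $m\geq4$.
\end{corollary}
\begin{proof}
The net is constructed in \cite{KL}. Its Hilbert space is the finite sum of the spaces $\cH_{h_{r,s}}\otimes\cH_{h_{r,s}}$, so $K$ has compact resolvent. The dimension of $\Phi_{r,s}$ is $2h_{r,s}$, and
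\[
2h_{1,2}=\frac{m-2}{2(m+1)},\qquad2h_{2,1}=\frac{m+3}{2m}.\qedhere
\]
\end{proof}

\begin{remark}
The $\Phi_{1,2}$ perturbations with $m=3,4,6$ are those associated in the physics literature with the scattering theories of type $E_8$, $E_7$ and $E_6$. The theorem also covers the magnetic and thermal perturbations of the three-state Potts model, with $d=2/15$ and $d=4/5$. It covers the perturbation of every diagonal $SU(N)_k$ model by a real component of the fundamental field, for which $d=(N^2-1)/(N(N+k))$. Neither rationality nor integrability enters the proof.
\end{remark}

\section{Outlook}

The condition $d<1$ is used both in Section \ref{S:field} and in Lemma \ref{causal}. For $1\le d<2$, which includes the $\Phi_{1,3}$ flows, the regularised interaction will need corrections of higher order in the coupling. Theorem \ref{localbound} has no restriction on dimensions and may be useful there. For the integrable examples, the next problem is to determine the particle spectrum of the nets constructed here, and to compare their scattering operators with those proposed in \cite{Za}.

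\end{document}
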